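\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Components of isoholonomic loci]{Components of isoholonomic loci of flat cone surfaces and their monodromy}
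\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Strata of $k$-differentials are the loci of flat cone surfaces with a prescribed holonomy character of finite order. Their components were classified by Apisa-Aygun. We extend the classification to all holonomy characters. In genus at least two, for any number of cone points and any real cone angles, the nonhyperelliptic components of a locus with infinite holonomy correspond to the orbits of spin lifts of the holonomy. There are no sporadic components.

In genus at least three we prove the stronger statement in Teichm\"uller space: the marked flat surfaces with a given irrational winding number function form exactly one nonhyperelliptic component. Its monodromy group is therefore the whole framed mapping class group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

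Let $\kappa=(m_1,\dots,m_n)$ be a tuple of real numbers with sum $2g-2$, where $n\geq 1$ and $2g-2+n>0$. A genus $g$ Riemann surface $X$ with marked points $P=\{p_1,\dots,p_n\}$ carries a multivalued holomorphic $1$-form $\eta$ on $X-P$, unique up to scale, that has no zeros, has multipliers of modulus one, and has \emph{order} $m_i$ at $p_i$. The metric $|\eta|^2$ is flat with cone angle $2\pi(m_i+1)$ at $p_i$; see Troyanov \cite{Tro}. We allow $m_i\leq -1$ and then call $p_i$ a \emph{pole}.

The multipliers of $\eta$ define the \emph{holonomy map} $\Hol:\cT_{g,n}\to H^1(\Sigma_{g,n};\bR/\bZ)$ on Teichm\"uller space. Let $\chi$ be a character whose value on the loop $\delta_i$ around $p_i$ is $m_i$, and let $\Mod[\chi]$ be its stabilizer in the pure mapping class group $\Mod$. The \emph{isoholonomic locus} of $\chi$ is
\[ \cF_g(\kappa,\chi):=\Hol^{-1}(\chi)/\Mod[\chi]. \]
These loci were introduced by Veech \cite{Vee}. Ghazouani-Pirio \cite{GP1,GP2} studied them in genus one and observed that they need not be connected. Call a component \emph{hyperelliptic} if each of its surfaces has a hyperelliptic involution that is an isometry.

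If $\chi$ has finite order $k$, then $\eta^k$ is a primitive $k$-differential, and the components of these loci are the primitive components of the projectivized stratum with orders $k\kappa$. Following work of Kontsevich-Zorich \cite{KZ}, Lanneau \cite{Lan}, Boissy \cite{Boi}, and Chen-Gendron \cite{CG}, they were classified by Apisa-Aygun \cite[Theorem 1.1]{AA}. For $g\geq 2$, and outside a list of exceptions with $k\leq 3$, there is one nonhyperelliptic component or there are two, separated by the Arf invariant.

This accounts for countably many characters. We treat all the others.

A \emph{framing} is a class $w\in H^1(UT\Sigma_{g,n};\bR)$ that takes the value $1$ on the fiber and $m_i+1$ on the tangent lift of $\delta_i$. The winding numbers of the flat metric define a framing $W(X)$, whose reduction mod $1$ is $\Hol(X)$. The framings that reduce to $\chi$ form a torsor over $H^1(\Sigma_g;\bZ)$. Their $4^g$ reductions mod $2$ are the \emph{spin lifts} of $\chi$. Our main theorem is as follows.

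\begin{thm}\label{T1}
Let $g\geq 2$, let $\kappa$ be arbitrary, and let $\chi$ have infinite order. Then $W$ mod $2$ induces a bijection from the nonhyperelliptic components of $\cF_g(\kappa,\chi)$ to the $\Mod[\chi]$-orbits of spin lifts of $\chi$. In particular:
\begin{itemize}
\item If some integer combination of the $m_i$ is an odd integer, there is exactly one nonhyperelliptic component.
\item Otherwise there are between $1$ and $4^g$ of them, and exactly $4^g$ for almost every $\chi$.
\end{itemize}
\end{thm}

The hyperelliptic components are fixed loci of involutions and are listed in Section \ref{S:Framings}. So Theorem \ref{T1} and \cite{AA} together determine the components for every holonomy character. We neither use nor reprove the finite order case.

\subsection{Components in Teichm\"uller space}

Write $\cT(w):=W^{-1}(w)\subseteq\cT_{g,n}$ and call its components \emph{leaves}. A framing, or one of its leaves, is \emph{irrational} if the framing takes an irrational value. Equivalently, the holonomy has infinite order.

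\begin{thm}\label{T2}
If $g\geq 3$ and $w$ is irrational, then $\cT(w)$ has exactly one nonhyperelliptic component. Consequently, the orbifold fundamental group of the corresponding component of $\cF_g(\kappa,\chi)$ surjects onto the stabilizer of $w$ in $\Mod$.
\end{thm}

The closest earlier result is the theorem of Calderon-Salter \cite{CS} that, for $g\geq 5$, the monodromy group of a nonhyperelliptic component of a stratum of holomorphic abelian differentials is the stabilizer of its framing. Our argument is different and needs no generating set for that stabilizer.

\subsection{Cusps, density, and the proofs}

Irrational leaves are usually not closed in moduli space, so the algebraic compactification used in \cite{AA} is not available. In fact an intermediate step of our proof is the following.

\begin{thm}\label{T:Dense}
If $g\geq 2$, every irrational nonhyperelliptic leaf has dense image in $\cM_{g,n}$.
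\end{thm}

Section \ref{S:Degen} describes leaves near nodal surfaces, using a version with real weights of the level graphs of \cite{BCGGM}. Section \ref{S:GenusOne} treats genus one. In Section \ref{S:Cusps} we show that every irrational leaf degenerates to a union of spheres. The new point is that short curves with small nonzero winding numbers can be pinched inside a leaf. Curves with winding number zero are handled by collapsing cylinders, as in \cite{AA}. Section \ref{S:Dense} deduces Theorem \ref{T:Dense}. Density puts every leaf in a standard form, and Section \ref{S:Main} compares the standard forms. The plan of degenerating and then solving a problem about the symplectic lattice follows the work of Calsamiglia-Deroin-Francaviglia \cite{CDF} and Calsamiglia-Deroin \cite{CD} on isoperiodic foliations.

In Section \ref{S:Teich} we prove Theorem \ref{T2} for generic framings. We then pass to all irrational framings using density and a finite generation statement, which is proved by the method of Ershov-He \cite{EH} and Church-Ershov-Putman \cite{CEP}.

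\subsection{An open question}

We do not know whether Theorem \ref{T2} holds in genus two. There we show only that the nonhyperelliptic components of $\cT(w)$ are permuted transitively by the mapping classes that act trivially on $H_1(UT\Sigma_{2,n})$.

\section{Framings and leaves}\label{S:Framings}

The \emph{angle} of a point of order $m$ is $\theta=m+1$. For an oriented simple closed curve $c$ with tangent lift $\hat c$ we write $w(c)=w(\hat c)$. Thus
\begin{equation}\label{E:W}
W(X)(c)=\frac{1}{2\pi i}\int_c d\log\eta(c').
\end{equation}
A framing, or one of its leaves, is \emph{regular} unless the framing is integral with all $m_i\geq 0$. So the surfaces on nonregular leaves are exactly the holomorphic abelian differentials. For a holomorphic $1$-form $\alpha$, let $\nabla\alpha:=\eta\,d(\alpha/\eta)$. This is a quadratic differential with at most simple poles at $P$. The submersion statement below is due to Veech \cite{Vee} and Apisa-Bainbridge-Wang \cite{ABW}.

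\begin{lem}\label{L:Conormal}
Along a regular leaf, $W$ is a submersion. The leaf is a closed complex submanifold of dimension $2g-3+n$ with conormal space $\nabla H^0(K_X)$.
\end{lem}
\begin{proof}
Represent a tangent vector by a Beltrami differential $\mu$ vanishing near $P$. Then $\dot\eta=(u+\mu)\eta$, where $du$ represents $2\pi i\dot W$. Since $\dot\eta$ is closed, $du\wedge\eta=-d(\mu\eta)$. Multiply by $\alpha/\eta$ and integrate by parts to get $2\pi i\int\dot W\wedge\alpha=\int d(\alpha/\eta)\wedge\mu\eta$. The right side is the pairing of $\mu$ with $\nabla\alpha$. Finally, $\nabla$ is injective unless $\eta$ is a holomorphic $1$-form.
\end{proof}

If $\beta$ is a closed $1$-form with compact support in $X-P$ and with the multipliers of $\eta$, then $\eta+s\beta$, for small $s\in\bC$, defines a holomorphic curve in the leaf of $X$.

Forgetting a point of order zero is a fibration of Teichm\"uller spaces with connected fibers, and it induces a bijection on leaves. Suppose that no order is zero. By Baire's theorem and analyticity, a regular hyperelliptic leaf lies in the fixed locus of one hyperelliptic involution $J$ preserving the orders. Since $J=-1$ on $H^1(\Sigma_g)$, only one framing is $J$-invariant. So $W$ is constant on the fixed locus, which therefore equals the leaf. Comparing dimensions, this happens exactly when $J$ has two orbits on $P$. Then $\kappa$ has the form $(a,b)$, $(a,b,b)$, or $(a,a,b,b)$.

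Now let $g\geq 2$. Set $V=H_1(UT\Sigma_{g,n};\bZ)$ and $H=H_1(\Sigma_g;\bZ)$. Let $\cK\subseteq\cI$ be the kernels of the actions of $\Mod$ on $V$ and on $H$. For $n=1$, $\cK$ is the Chillingworth subgroup. Let $f\in V$ be the fiber, and let $V_0$ be spanned by $\epsilon_0:=2f$ and $\epsilon_i:=\hat\delta_i-f$. These satisfy $\epsilon_1+\dots+\epsilon_n=(g-1)\epsilon_0$.

For disjoint nonseparating curves $c,c'$, say that $T_cT_{c'}^{-1}$ has \emph{type $0$} if they bound a genus one subsurface without marked points. It has \emph{type $i\geq1$} if they bound an annulus whose only marked point is $p_i$. Let $\cS\subseteq V$ be the set of tangent lifts of nonseparating simple closed curves.

\begin{lem}\label{L:Algebra}
\begin{enumerate}
\item The action on $V$ identifies $\cI/\cK$ with $\Hom(H,V_0)$.
\item If $x\in\cS$, $y\in 2V+V_0$, and $x+y$ has primitive image in $H$, then $x+y\in\cS$.
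\item Suppose that the images of two tuples in $\cS$ are parts of bases of $H$ and differ by an element of $\Sp(H)$. Then the tuples differ by a mapping class.
\end{enumerate}
\end{lem}
\begin{proof}
The twist $T_c$ acts by $x\mapsto x+\langle x,c\rangle\hat c$. So separating twists act trivially, and an element of type $i$ acts by $x\mapsto x\pm\langle x,c\rangle\epsilon_i$. These elements generate $\cI$, by \cite{Pow,J1} and the Birman exact sequence. This gives (1).

In $V/(2V+V_0)=H_1(UT\Sigma_g;\bZ/2)$, the class $\hat c$ depends only on the mod $2$ homology class of $c$, by Johnson \cite{J2}. An element of $2V+V_0$ that maps to zero in $H$ lies in $V_0$. So in (2), any nonseparating curve $c$ with the homology class of $x+y$ has $\hat c\in x+y+V_0$. Likewise, two elements of $\cS$ with the same image differ by an element of $V_0$. Now (2) and (3) follow from (1).
\end{proof}

We note two consequences of Lemma \ref{L:Conormal}, both obtained by lifting paths in a leaf to nearby leaves. The closure of a union of leaves, and also the interior of that closure, contains every regular leaf that it meets. For $h\in\cK$, the union of the regular leaves fixed by $h$ is open.

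\section{Degenerations}\label{S:Degen}

We identify a multicurve $\Gamma$ with its dual graph. A framing $w$ restricts to a framing $w_v$ of each piece $v$. The \emph{special points} of $v$ are its marked points and its nodes. The two ends of an edge $e$ have opposite angles $\pm w(e)$. Call $|w(e)|$ the \emph{weight} of $e$. Direct $e$ from its \emph{upper} end, where the angle is positive, to its \emph{lower} end. Edges of weight zero are directed arbitrarily. We say that $\Gamma$ is \emph{admissible} if its nonseparating edges have nonzero weight and it has no directed cycle.

Let $X_0$ be a point of augmented Teichm\"uller space at which $\Gamma$ is pinched. Nearby surfaces have plumbing coordinates $(y,\tau)$. Here $y$ deforms the components, and the node $e$ is replaced by $zz'=t_e=e^{2\pi i\tau_e}$. On the family over the $(y,t)$-polydisc, choose a meromorphic section $\omega$ of the relative dualizing sheaf whose divisor consists of disjoint sections missing the special points.

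Consider forms $\eta$ with orders $\kappa$ and arbitrary multipliers in $\bC^\times$. Up to scale, they correspond to sections $\xi=d\log(\eta/\omega)$ of the dualizing sheaf with prescribed simple poles and residues. These form a holomorphic affine bundle $\cA$ over the whole polydisc, modeled on the Hodge bundle. A point of $\cA$ over $t=0$ is a tuple of such forms on the components, with opposite complex angles at each node.

Formula \eqref{E:W} gives each $\eta$ a complex framing $w_\eta$. Its restrictions to the pieces define a holomorphic map $F$ from $\cA$ to the affine space of tuples of complex framings with orders $\kappa$ at $P$ and opposite angles $\pm\theta_e$ at the nodes. Near a node, $\eta=z^{\theta_e}u(z,z')\,dz/z$ with $u$ a holomorphic unit. Integrating across the nodes, a curve $\gamma$ with intersection numbers $\gamma_e$ has
\begin{equation}\label{E:Plumb}
w_\eta(\gamma)=\sum_e\gamma_e\theta_e\tau_e+h_\gamma,
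\end{equation}
where $h_\gamma$ is holomorphic on $\cA$. Both $F$ and $h_\gamma$ are affine on fibers.

\begin{lem}\label{L:Compact}
Let $X_j\to X_0$, and let $\eta_j$ be the flat form of $X_j$. Along a subsequence:
\begin{enumerate}
\item $\eta_j$ converges in $\cA$ to a tuple of forms with multipliers of modulus one.
\item The edges with nonzero limiting weight contain no directed cycle.
\item Suppose that $\{|\Re\zeta|<R_j\}/2\pi i\bZ$ is an embedded annulus in $X_j-P$ homotopic to $e$, with $R_j\to\infty$, and write $\eta_j=e^{\psi_j}d\zeta$. Then $\psi_j'-W(X_j)(e)\to0$ uniformly on compact sets, where $e$ is oriented by $\Im\zeta$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that the norms $N_j$ of the $\xi_j$ tend to infinity. Then $\xi_j/N_j$ subconverges to a nonzero section of the dualizing sheaf of $X_0$ with imaginary periods on every component. Its residues $\rho_e$ are real, are not all zero, and form a cycle in $\Gamma$. The imaginary part of \eqref{E:Plumb} gives $\sum\rho_e\theta_e\Im\tau_e=O(N_j)$. This is impossible, as $\theta_e/N_j\to\rho_e$ and $\Im\tau_e\to\infty$. So (1) holds. Applying \eqref{E:Plumb} to a directed cycle now gives (2).

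In (3), compact parts of the annulus move arbitrarily deep into the plumbing region. There $d\log z/d\zeta\to\pm1$, since an injective holomorphic self-map of $\bC^\times$ is a multiple of $z^{\pm1}$. The claim follows from the local form of $\eta$.
\end{proof}

\begin{prop}\label{P:Glue}
Let $\Gamma$ be admissible for $w$, let $L_v\subseteq\cT(w_v)$ be regular leaves, and let $X_0\in\prod L_v$.
\begin{enumerate}
\item Exactly one leaf $L\subseteq\cT(w)$ has closure meeting $\prod L_v$. It is regular, and its closure contains $\prod L_v$. We say that $L$ \emph{degenerates along $\Gamma$} to the $L_v$.
\item If $X\in\cT_{g,n}$ is close enough to $X_0$, and each $W(X)(e)$ is close enough to $w(e)$, then the leaf of $X$ degenerates along $\Gamma$.
\item Suppose that $w^j\to w$ and that leaves $L^j_v\subseteq\cT(w^j_v)$ contain points converging to the components of $X_0$. Then the corresponding leaves $L^j\subseteq\cT(w^j)$ contain points converging to a point of $L$.
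\end{enumerate}
\end{prop}
\begin{proof}
At the point of $\cA$ given by $X_0$, the restriction of $F$ to $t=0$ is a submersion. Indeed, the fiber directions realize all variations of the $\theta_e$, and Lemma \ref{L:Conormal} realizes all variations in each $H^1(\Sigma_v)$.

Choose a spanning tree. For each edge $e$ outside it, let $\gamma(e)$ be a curve crossing $e$ once positively and otherwise crossing only tree edges. Set $\tau'_e=\tau_e+h_{\gamma(e)}/\theta_e$, and set $\tau'_e=\tau_e$ on the tree. This multiplies each $t_e$ by a unit. So $\cA$ has local coordinates $(F,x,t')$, where $x$ runs over a ball. In these coordinates, for a framing $w'$ whose restrictions are near the $w_v$, the set $\cT(w')$ is given by
\[ F=(w'_v),\qquad \sum_e\gamma_e\,w'(e)\,\tau'_e=w'(\gamma),\qquad \Im\tau'_e>R, \]
where $\gamma$ runs over the chosen curves and $R$ is large. This is the product of the ball with a convex set. The convex set contains points with all $\Im\tau'_e$ arbitrarily large: choose a function on the vertices that decreases along every edge, and make $|w'(e)|\Im\tau'_e$ a large multiple of its drop along each nonseparating $e$.

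The equations are submersive, so these framings are regular, by the formula in the proof of Lemma \ref{L:Conormal}. By Lemma \ref{L:Compact}, every $X$ as in (2) lies in this chart. All the claims follow, using for (1) that $\prod L_v$ is connected.
\end{proof}

By uniqueness, degenerations can be done in stages. If $L$ degenerates along $\Gamma$, it degenerates along every admissible $\Gamma'\subseteq\Gamma$. If $L_v$ degenerates along $\Gamma_v$ and $\Gamma\cup\Gamma_v$ is admissible, then $L$ degenerates along $\Gamma\cup\Gamma_v$. The last hypothesis holds whenever the weights on $\Gamma_v$ are nonzero.

A \emph{cusp} is a degeneration whose pieces are spheres. Given $w$, a cusp determines its leaf. A \emph{bundle} is the nonempty set of all edges from a vertex $u$ to a vertex $v$, provided there is no longer directed path from $u$ to $v$. So the bundles are the edges of the Hasse diagram of $\Gamma$. Write $m(S)$ for the total order of a set $S$ of special points. We use three moves on cusps.

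\smallskip
\noindent\textbf{Contracting.} Deleting a bundle from the multicurve preserves admissibility. A bundle of size $r$ yields a piece of genus $r-1$. Contracting bundles of size one leads to a \emph{reduced} cusp, meaning one with no such bundles. A reduced cusp has no separating edges. The presence of an irrational order survives reduction, as the orders on a sphere sum to $-2$.

\smallskip
\noindent\textbf{Splitting.} We may split a set $S$ off a sphere if $S$ and its complement each have at least two points and $m(S)\neq-1$. The new edge has weight $|m(S)+1|$, and the side containing $S$ is the lower one exactly when $m(S)>-1$. On the other side, $S$ is replaced by one point of order $m(S)$.

\smallskip
\noindent\textbf{Isolating.} Given two edges of a larger bundle, split their lower ends off the lower vertex. The two edges now form a bundle.

\section{Genus one leaves}\label{S:GenusOne}

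The following coordinates are those of Ghazouani-Pirio \cite{GP2}. Write the marked points of $\bC/(\bZ+\tau\bZ)$ as $z_i$, with real coordinates $x_i\in\bR^2$ in the basis $(1,\tau)$. Then $\cT_{1,n}=\bH\times\widetilde M$, where $M$ is the space of tuples $(x_i)$ that are distinct mod $\bZ^2$, up to translation. The flat form is $e^{cz}\prod\vartheta(z-z_i)^{m_i}dz$ with $\vartheta$ the odd theta function. Computing its winding numbers identifies framings with $\bR^2$ so that
\[ W=\sum m_ix_i=:(u,v). \]
The group $\Mod$ acts through $\mathrm{SL}(2,\bZ)\ltimes(\sum\bZ m_i)^2$. The group $A\subseteq\bR$ generated by $u$, $v$, and the $m_i$ contains the winding number of every nonseparating simple curve.

\begin{prop}\label{P:GenusOne}
Let $L\subseteq\cT(w)$ be a genus one leaf with $\kappa\neq0$.
\begin{enumerate}
\item Any two leaves of $\cT(w)$ differ by a product of separating twists.
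\item If $A$ is not cyclic, $L$ is dense in $\cM_{1,n}$.
\item $L$ contains surfaces with a nonseparating curve whose hyperbolic length and winding number are both arbitrarily close to zero.
\item If $w$ is irrational, $L$ has a reduced cusp with an irrational order.
\item If $\kappa=(\mu,-\mu)$ with $\mu>0$ and $A=\frac{\mu}{N}\bZ$, then $z_1-z_2$ has order $N\geq2$, and $L$ has a cusp with two edges, of weights $\mu/N$ and $\mu-\mu/N$.
\end{enumerate}
\end{prop}
\begin{proof}
A nonempty fiber of $W$ in $M$ is an affine space minus a locally finite union of subspaces of codimension two. So it is connected. The group $\pi_1(M)$ is generated by meridians, which are separating twists. This gives (1).

If $A$ is not cyclic, then either $\sum\bZ m_i$ is dense in $\bR$, or $(u,v)$ is a nontorsion point of a torus. Either way its orbit is dense in $\bR^2$, and (2) follows.

If all $z_i$ are real and $\Im\tau$ is large, the horizontal curve is short and has winding number zero. When $A$ is cyclic we may assume $v=0$, and then $L$ contains such surfaces. Otherwise $L$ accumulates on them by (2). This gives (3).

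Let $\mu$ be the sum of the positive orders. Then $A\neq\mu\bZ$, since otherwise only two orders are nonzero and their points coincide. So we may change the marking to have $v\notin\mu\bZ$. If $\kappa$ is rational and $w$ is not, we may take $v$ irrational. Put the points of positive order at height $v/\mu$ and the others at height $0$, and let $\Im\tau\to\infty$. The limit is a cusp with two edges, of weights $\mu\{v/\mu\}$ and $\mu-\mu\{v/\mu\}$. This gives (4). For (5), take $v=\mu/N$.
\end{proof}

\begin{lem}\label{L:ThreePoints}
If $n=3$, no order is zero, and $(u,v)\notin(\sum\bZ m_i)^2$, then $\cT(w)$ is connected.
\end{lem}
\begin{proof}
We adapt the Zariski-van Kampen argument to show that every loop in $M$ based in the fiber is homotopic into the fiber. Identify $\bR^2$ with $\bC$, put $x_3=0$, and use the coordinates $s=W-w$ and $y=x_1$. Then $M$ is $\bC^2$ minus a locally finite family of lines $y=\alpha s+\beta$. There are three slopes, say with $|\alpha|<C$, and no two lines meet over $s=0$.

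Our loop lies in some $Q=\{|y|+C|s|<R\}$. Let $s_1,\dots,s_k$ be the values of $s$ at the multiple points in $Q$. The part of $Q\cap M$ over a maximal ray $[1,\infty)s_l$ is a connected hypersurface with nonempty boundary. So finger moves push the loop off all these hypersurfaces. On their complement, choose a smooth function $a$ with $|a|<C$ that equals the slope along each line. Transport along $dy=a\,ds$, as $s$ moves radially to $0$, stays in $Q\cap M$. It carries the loop into the fiber.
\end{proof}

\section{Cylinders and cusps}\label{S:Cusps}

This section is devoted to the following theorem.

\begin{thm}\label{T:Cusp}
Every irrational leaf of positive genus has a reduced cusp with an irrational order.
\end{thm}

We begin with a maximum principle. In the case with poles it is an analytic form of an argument of Chen \cite{Che}. For a flat surface $Y$, write $Y^\circ$ for the complement of the marked points, and view the holonomy $\chi$ as a unitary local system.

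\begin{lem}\label{L:Max}
Fix orders on a surface of genus $h$, where either $h\geq2$, or $h=1$ and all orders vanish. No nonempty compact set $K$ in moduli space has the following property. For each $Y\in K$ there is a subspace $U\subseteq H^1_c(Y^\circ;\chi)$ such that:
\begin{itemize}
\item $U$ is everything if $\chi\neq1$, and contains a hyperplane defined over $\bR$ if $\chi=1$;
\item each class in $U$ has a representative $\beta$ for which $\eta+s\beta$ defines a point of $K$ for all small $s\in\bC$.
\end{itemize}
\end{lem}
\begin{proof}
If $h=1$, then $U$ contains a real class that is nonzero in $H^1(Y)$. It changes the modulus of the torus, so $|j|$ has no maximum on $K$.

Let $h\geq2$. If the curve $\eta+s\beta$ has zero tangent vector, then $\beta^{0,1}/\eta=\bar\partial\xi$ for a vector field $\xi$ vanishing at the marked points. Hence $\beta=c\eta+d(\eta(\xi))$ with $c$ constant. So $[\beta]=c[\eta]$ in $H^1(Y^\circ;\chi)$. If there are no poles, then $\eta$ has a class in $H^1_c$ and the equality holds there too.

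At $p_i$, write $\eta=(c_iz^{\theta_i-1}+\cdots)dz$ and set $\sigma_i=|c_i|\,\|dz\|^{\theta_i}$. The norm is the one for which the standard coordinate of the hyperbolic cusp has $\|dz\|=1$. By Wolpert \cite[Corollary 7]{Wol}, its Chern form is a positive multiple of the Takhtajan-Zograf K\"ahler form, so $-\log\|dz\|$ is strictly plurisubharmonic. Along our curves $z$ and $c_i$ do not change. Fix $j$ with $\theta_j>0$. Then $-\log\sigma_j$ is strictly subharmonic along any of these curves that is immersed.

\noindent\textbf{Case 1: Some $\theta_i\leq0$.} The image of $U$ in $H^1(Y^\circ;\chi)$ has dimension at least $2h-2\geq2$. So one of the curves through $Y$ is immersed. The function $\log(\sigma_i/\sigma_j)$ on moduli space is strictly subharmonic along it, and hence has no maximum on $K$.

\noindent\textbf{Case 2: There are no poles.} Use $\log(\sqrt{\mathrm{area}}/\sigma_j)$ instead. It suffices to find $\beta\in U-\bC[\eta]$ such that the Hermitian area form is positive semidefinite on the span of $[\eta]$ and $\beta$.

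Suppose that $\chi\neq1$. If some order is an integer, take the differential of a bump function at that point. If no order is an integer, then $\sum\lceil m_i\rceil p_i$ has degree at least $2h-1$. So there is a nonconstant function $u$ with poles bounded by this divisor, and we take $[u\eta]$.

Suppose that $\chi=1$. The image of $U$ in $H^1(Y;\bC)$ contains the symplectic complement $v^\perp$ of a real class $v\neq0$. If $[\eta]\in v^\perp$, take a lift of $v$. Otherwise take a lift of a nonzero holomorphic class in $v^\perp$.
\end{proof}

Write $\ell_\cB$ for the total hyperbolic length of a multicurve $\cB$. Call $\cB$ \emph{pinchable} in $L$ if $\inf_L\ell_\cB=0$. The empty multicurve is pinchable. The last paragraph of the next proof is modeled on the proof of \cite[Theorem 7.1]{AA}.

\begin{prop}\label{P:Dichotomy}
Let $L\subseteq\cT(w)$ be a regular leaf with $g\geq2$. Let $\cB$ be pinchable in $L$, with nonzero winding numbers. Then one of the following holds.
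\begin{enumerate}
\item There are $X_j\in L$ and nonseparating curves $a_j\notin\cB$ with $\ell_{\cB\cup a_j}(X_j)\to0$ and $w(a_j)\to0$.
\item $\cB$ is nonempty and is contained in a cusp of $L$.
\end{enumerate}
\end{prop}
\begin{proof}
Assume that (1) fails. Consider the limits in $\overline{\cM}_{g,n}$, with the weights given by Lemma \ref{L:Compact}, of sequences $X_j\in L$ with $\ell_\cB(X_j)\to0$. Choose a limit $X_0$ with the most nodes. Its graph is admissible, by Lemma \ref{L:Compact} and the failure of (1).

Fix a vertex, and let $K$ be the set of surfaces that occur at that vertex in limits with the same graph and weights. A diagonal argument and maximality show that $K$ is compact. We check that $K$ has the property in Lemma \ref{L:Max}.

For $Y\in K$, choose a rose with petals $\gamma_1,\dots,\gamma_r$ onto which $Y^\circ$ retracts. Poincar\'e duality identifies $H^1_c(Y^\circ;\chi')$ with $\{c\in\bC^r:\sum c_i(1-\chi'(\gamma_i))=0\}$. Smoothing the twisted cycle $c$ gives a closed form that is supported near the rose and depends continuously on $(c,\chi')$. Let $\chi_j\to\chi$ be the holonomies on $Y^\circ$ of a sequence converging to this limit. Their subspaces of $\bC^r$ subconverge to a subspace $U$. If $\chi\neq1$, it is all of $H^1_c$. If $\chi=1$, it contains a hyperplane defined over $\bR$, because the $\chi_j$ are unitary. The deformations $\eta_j+s\beta_j$ stay in $L$, still pinch $\cB$, and converge to $\eta+s\beta$. This is the required property.

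So every component of $X_0$ is a sphere or a torus with a nonzero order. These are regular, so by Proposition \ref{P:Glue}, $L$ degenerates to spheres and tori along a multicurve containing $\cB$. A torus would give (1), by Proposition \ref{P:GenusOne} (3). So we have a cusp.

If $\cB$ were empty, we could reduce this cusp, isolate two edges of a bundle, and contract them. This creates a torus, which again gives (1).
\end{proof}

\begin{lem}[Pinching]\label{L:Pinch}
There is $\ell_0>0$, depending only on $g$ and $\kappa$, with the following property. Suppose that $X\in L\subseteq\cT(w)$, that $\ell_\cB(X)<\ell_0$, and that $0<|w(e)|\leq\frac12$ for all $e\in\cB$. Then $\cB$ is pinchable in $L$.
\end{lem}
\begin{proof}
The Teichm\"uller metric induces a complete metric on $L$. By Ekeland's variational principle, it is enough to bound the norm of $d\log\ell_\cB|_{TL}$ from below where $\ell:=\ell_\cB$ is small. By Gardiner \cite{Gar}, $d\ell$ is represented, up to a constant, by $\Theta=\sum_e\Theta_e$. Here $\Theta_e$ is the pushforward of $(dz/z)^2$ from the annular cover $\bH/(z\sim e^{\ell_e}z)$. By Lemma \ref{L:Conormal}, we must show that $\|\Theta-\nabla\alpha\|_1\geq c\,\ell$ for all holomorphic $\alpha$, with $c>0$ uniform.

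Since the holonomy is unitary, $\log|\alpha/\eta|$ is single-valued. So for $\alpha\neq0$, Stokes' theorem gives $\int\partial\log|\alpha/\eta|\wedge\bar\alpha=0$. That is,
\begin{equation}\label{E:Orth}
\int_X\nabla\alpha\cdot\frac{\bar\alpha}{\alpha}=0.
\end{equation}

Suppose that $\|\Theta-\nabla\alpha\|_1=o(\ell)$ along a sequence with $\ell\to0$. On the collar of $e$, take the coordinate $\zeta\in\bC/2\pi i\bZ$ with $(dz/z)^2=k_e\,d\zeta^2$ and $k_e<0$. This differential has mass $(1+o(1))\pi\ell_e$ on the collar. It differs from $\Theta_e$ by $o(\ell_e)$ in $L^1(X)$.

Pass to a subsequence, and ignore the curves with $\ell_e=o(\ell)$. On each remaining collar, Cauchy's formula gives $\nabla\alpha=(1+o(1))k_e\,d\zeta^2$ uniformly on the middle three quarters. Write $\alpha=\phi\,d\zeta$ and $\varepsilon=w(e)$. Integrate $d(\alpha/\eta)=\nabla\alpha/\eta$ around a circle of the collar, and use Lemma \ref{L:Compact} (3). This gives
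\[ (e^{-2\pi i\varepsilon}-1)\phi=k_e\int_0^{2\pi i}e^{-\varepsilon s}(1+o(1))\,ds=k_e\left(\frac{1-e^{-2\pi i\varepsilon}}{\varepsilon}+o(1)\right). \]
The fraction has modulus at least $4$. So $\phi=-(1+o(1))k_e/\varepsilon$, and $\bar\phi/\phi\to1$ on the middle three quarters. Therefore
\[ \left|\int_X\Theta\cdot\frac{\bar\alpha}{\alpha}\right|\geq\left(\frac34-\frac14-o(1)\right)\pi\ell, \]
which contradicts \eqref{E:Orth}.
\end{proof}

The next lemma is contained in \cite[Section 6]{AA}. We include a direct proof.

\begin{lem}\label{L:Simple}
If a surface in $L$ has a nonseparating Euclidean cylinder, then some surface in $L$ has one that is \emph{simple}: each boundary component is one saddle connection, traversed once.
\end{lem}
\begin{proof}
Choose the surface and the maximal cylinder $C$ with the fewest boundary saddle connections, counted with multiplicity. Normalize the core curve to have period $1$. Suppose that the top of $C$ is $s_1+\dots+s_r$ with $r\geq2$. As $C$ is nonseparating, one of these, say $s_1$, can be reached from above by a path that starts in $C$ and misses $\bigcup s_k$. Let $\lambda\in(0,1)$ be its length.

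Deform $\eta$ by closed forms $\beta$, now allowing $\beta$ to be a multiple of $dz/z$ near poles of integer order. By minimality the $s_k$ remain parallel, so the ratios of their periods are constant. Hence every such $\beta$ vanishes on the twisted cycle $s_1-\lambda\sum s_k$. By duality, this cycle bounds a flat section $\phi$ on the complement of $\bigcup s_k$ that vanishes near the poles. The function $|\phi|$ is locally constant.

Let $\phi_0$ be the value of $\phi$ on $C$. The value above $s_1$ is $\phi_0-(1-\lambda)$, and it has modulus $|\phi_0|$. So $\Re\phi_0>0$. The value above any other $s_k$ is $\phi_0+\lambda$, or $\phi_0+2\lambda$ if $s_k$ occurs twice. Both have modulus greater than $|\phi_0|$. So no $s_k$ occurs twice, and $s_2+\dots+s_r$ bounds the union of the components not containing $C$. This union has no poles. Stokes' theorem for $\phi\eta$ on it gives $(\phi_0+\lambda)(1-\lambda)=0$, a contradiction.
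\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Cusp}]
Induct on $2g+n$. Genus one is Proposition \ref{P:GenusOne} (4), so let $g\geq2$.

\noindent\textbf{Case 1: Some surface in $L$ has a nonseparating Euclidean cylinder.} Make it simple, and shrink a cross curve $\sigma$ to zero while fixing the complement of the cylinder. This pinches the boundary of a neighborhood of $\sigma$. The limit consists of a pair of pants and a connected surface $X'$ of type $(g,n-1)$ or $(g-1,n+1)$. The nodes have positive angles on $X'$, so the graph is admissible. The homology of $X-P$ is generated by curves missing $\sigma$ together with the core curve, whose holonomy is trivial. So $X'$ has infinite holonomy. Apply the induction hypothesis to $X'$ and reduce.

\noindent\textbf{Case 2: There is no such cylinder.} The group $w(V)$ is finitely generated, so $w(V)\cap\bQ$ is discrete. Fix $\varepsilon\in(0,\frac12)$ with
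\begin{equation}\label{E:Eps}
w(V)\cap\bQ\cap(0,\varepsilon)=\emptyset.
\end{equation}
Let $\cB$ be a maximal pinchable multicurve whose weights lie in $(0,\varepsilon)$. Suppose that Proposition \ref{P:Dichotomy} (1) held. By Lemma \ref{L:Compact} (3), a very short curve with winding number zero is the core of a Euclidean cylinder. So $w(a_j)\neq0$ for large $j$, and Lemma \ref{L:Pinch} contradicts maximality. Hence $\cB$ is nonempty and lies in a cusp. Its weights are irrational by \eqref{E:Eps}. Reduce this cusp.
\end{proof}

\section{Free bundles and the proof of Theorem \ref{T:Dense}}\label{S:Dense}

Throughout this section, $g\geq2$ and no $m_i$ is zero. Let $L$ be an irrational leaf and let $Z$ be the closure of $\Mod\cdot L$ in $\cT_{g,n}$. A bundle in a cusp is \emph{free} if two of its weights have irrational ratio.

\begin{lem}\label{L:Vary}
Let $\Gamma$ be a cusp of a leaf in $Z$. Consider a bundle that is free, or that has size two and contracts to a genus one leaf that is dense in moduli space. Then for almost every small change of its weights that keeps their sum, some leaf in $Z$ has the cusp $\Gamma$ with the new weights. The other weights are unchanged.
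\end{lem}
\begin{proof}
Suppose first that the size is two. The genus one leaf $L_T$ is dense in either case, by Proposition \ref{P:GenusOne} (2). Let $L'_T$ be a leaf with the same orders that has a cusp with the new weights. Choose mapping classes $h_j$ of the torus such that $h_jL_T$ accumulates on $L'_T$, and extend them by the identity. Compose them with twists about the remaining edges so that the winding numbers of the curves $\gamma(e)$ stay bounded. This is possible because nonseparating edges have nonzero weight. The resulting framings subconverge, and Proposition \ref{P:Glue} (3) applies.

In general, isolate two edges $e_1,e_2$ whose weights have irrational ratio. Give $e_2$ its new weight at the expense of $e_1$, and undo the isolation. For almost every choice, the weights of $e_1$ and $e_3$ now have irrational ratio, and we repeat.
\end{proof}

\begin{prop}\label{P:Free}
If a cusp of a leaf in $Z$ has a free bundle, then $Z$ has nonempty interior.
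\end{prop}
\begin{proof}
Induct on the number of vertices. Suppose that there are two, joined by edges of weights $w_0,\dots,w_g$. Framings with these weights form a torsor over $H^1(\Gamma;\bR)$, on which $T_{e_i}$ is translation by $\pm w_i[e_i]$. These translations generate a dense subgroup when the $1/w_i$ are linearly independent over $\bQ$. That holds for almost all weights with the given sum. By Lemma \ref{L:Vary} and Proposition \ref{P:Glue} (3), $Z$ contains every leaf with cusp $\Gamma$ and nearby weights. By Proposition \ref{P:Glue} (2), it contains an open set.

Suppose that there are more vertices. Contract the free bundle, choose a bundle at the resulting vertex, and undo the contraction. This singles out three vertices such that no directed path leaves them and returns. So moves among them can be checked in the subgraph that they span. They carry two bundles $\{e_1,\dots,e_r\}$ and $\{f_1,\dots,f_s\}$ that meet at a vertex $v$, and one of the two is free. It suffices to replace the three vertices by two that are joined by a free bundle. If one bundle has size one, contract it. So let $r,s\geq2$.

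\noindent\textbf{Case 1: Both bundles end at $v$.} Say that the first is free. Split off $\{e_1,f_1\}$, and contract $e_1$ and then $f_1$. The edge $e_2$ survives. Its weight can be varied beforehand by Lemma \ref{L:Vary}, and this does not change the total weight of the new bundle. So the new bundle can be made free.

\noindent\textbf{Case 2: Both bundles begin at $v$.} Say that the first is free, and that $e_1$ and $f_1$ have the largest weights in their bundles. We look for a set $S$ with $m(S)>-1$ that meets the two bundles in exactly $\{e_1,f_1\}$. If $m(e_1)+m(f_1)>-1$, take $S=\{e_1,f_1\}$. Otherwise all $m(e_i)$ and $m(f_j)$ lie in $(-1,0)$. Since the $m(e_i)$ are not all equal, $\{e_i,f_j:i,j\geq2\}$ has total order less than $-1$, and we let $S$ be its complement. Split off $S$, contract $e_1$ and $f_1$, and conclude as in Case 1.

\noindent\textbf{Case 3: The $e_i$ end at $v$ and the $f_j$ begin there.} Split off $\{e_1,f_1\}$. The new edge $d$ has angle $\theta=1+|w(e_1)|-|w(f_1)|$ on the new pair of pants, and we can vary $\theta$ beforehand. If $\theta>0$, contract $e_1$. The bundles become $\{d,e_2,\dots,e_r\}$ and $\{f_2,\dots,f_s\}$. If $\theta<0$, contract $f_1$. They become $\{e_2,\dots,e_r\}$ and $\{d,f_2,\dots,f_s\}$. The ratios of the weights in the bundle of $d$ are not constant under the variation, so we can make that bundle free. We are again in Case 3 with $r+s$ smaller. Continue until one bundle has size one.
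\end{proof}

\begin{prop}\label{P:Hyp}
If no cusp of a leaf in $Z$ has a free bundle, then $L$ is hyperelliptic.
\end{prop}
\begin{proof}
By Lemma \ref{L:Vary} and Proposition \ref{P:GenusOne} (2), every cusp of $L$ satisfies the following.
\begin{itemize}
\item[$(*)$] The weights of a bundle of size two, and the orders of all the other special points at its two vertices, lie in one line $\bQ\lambda$.
\end{itemize}
Call a vertex \emph{irrational} if one of its orders is.

\noindent\textbf{Step 1: A bundle at an irrational vertex has size two and irrational weights.} By $(*)$, it is enough to show that a bundle from $u$ to $v$ with edges $e_1,\dots,e_r$ and $r\geq3$ has only rational orders at $u$ and $v$. Its weights $w_i$ lie in a line $\bQ\lambda$. Isolating $e_1,e_2$ shows that $w_3-1\in\bQ\lambda$. So the weights are rational, and by $(*)$ so are all orders at $u$.

Suppose that a point $p$ of $v$ has irrational order. Let $k\leq r-2$ be the largest index such that $k=0$ or $S_1:=\{p,e_1,\dots,e_k\}$ has $m(S_1)>-1$. Let $S_2$ consist of the special points of $v$ outside $S_1\cup\{e_{k+1},e_{k+2}\}$. If $S_2$ contains some $e_i$, then $m(S_2)>-1$ by the maximality of $k$. Split off $S_1$ and $S_2$, unless they are singletons. Then $\{e_{k+1},e_{k+2}\}$ is a bundle with rational weights, and its lower vertex has the irrational order $m(S_1)$. This contradicts $(*)$.

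\noindent\textbf{Step 2: Two bundles at an irrational vertex.} Let $\theta_1,\theta_2$ and $\theta'_1,\theta'_2$ be their angles at the vertex. By $(*)$, $\theta'_j-1=q\theta_i$ and $\theta_i-1=q'\theta'_j$ for rationals $q,q'$. As $\theta_i$ is irrational, $q=q'=-1$. So
\begin{equation}\label{E:Rigid}
\theta_1=\theta_2=:\theta,\qquad\theta'_1=\theta'_2=1-\theta.
\end{equation}
Every other order at the vertex lies in $\bQ\theta\cap\bQ(1-\theta)=0$. In particular, there is no third bundle.

\noindent\textbf{Step 3: The shape of a reduced cusp with an irrational order.} Such a cusp exists by Theorem \ref{T:Cusp}. By Step 1, all its vertices are irrational. By Step 2, its Hasse diagram is a path or a cycle. By \eqref{E:Rigid}, the angle of the forward bundle increases by $1$ from each vertex to the next. So the diagram is a path $v_0,\dots,v_N$, and $N\geq2$ since $g\geq2$.

An interior vertex has exactly four special points. Indeed, a fifth would have order zero, so it would be a node. The other end of that node would have order $-2$, contrary to $(*)$. Thus an edge outside the bundles joins $v_0$ to $v_N$, and if there is one then the path is monotone.

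\noindent\textbf{Step 4: The ends.} Let $e_1,e_2$ be the bundle at $v_0$, with angle $\theta$, and let $S$ be the other special points of $v_0$. Then $m(S)=-2\theta$. Suppose that a nonempty proper subset $S_1\subset S$ has $m(S_1)\neq-\theta$. Split off $S_1\cup\{e_1\}$. One of $e_1,e_2$ is now a bundle of size one, and we contract it. The result is a reduced cusp with an irrational order and the same Hasse diagram, in which $v_1$ carries part of $S$. This contradicts Step 3.

So $S$ is one point of order $-2\theta$ or two points of order $-\theta$. The same holds at $v_N$. At the lower end of a monotone path these orders are positive, so none of these points is the lower end of an edge. Hence all edges lie in bundles, and $N=g$.

\noindent\textbf{Step 5: The involution.} Split each interior vertex between its two bundles, split off $S$ at each end where $|S|=2$, and contract the original bundles. Then $L$ degenerates to a chain of $g$ tori with two special points each, together with $n-2$ pairs of pants at the ends. By $(*)$ and Lemma \ref{L:Vary}, Proposition \ref{P:GenusOne} (5) applies to each torus. Substitute the cusp that it provides and reduce. By \eqref{E:Rigid} the two weights are equal, so the two points differ by $2$-torsion.

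So the chain has an involution $J$ that fixes the nodes, preserves the orders, and has a quotient of genus zero. It persists when we vary the $g$ moduli and the $g+n-3$ plumbing parameters. This gives a connected family of hyperelliptic surfaces of dimension $2g-3+n$. The framing is constant on it. This framing agrees with that of $L$ on every piece, and hence everywhere, since the graph is a tree. By Proposition \ref{P:Glue} (1), the family is an open subset of $L$. So $L$ is hyperelliptic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Dense}]
Forget the points of order zero. The union $G$ of the irrational nonhyperelliptic leaves is the complement of countably many proper closed complex analytic subsets of $\cT_{g,n}$. So it is connected and dense.

For a leaf $L\subseteq G$, let $O_L$ be the interior of the closure of $\Mod\cdot L$. It is nonempty by Propositions \ref{P:Free} and \ref{P:Hyp}, so it contains $L$. If $O_L$ meets $O_{L'}$, then each contains the orbit that defines the other, so they are equal. By connectedness, one $O_L$ covers $G$.
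\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S:Main}

We deduce Theorem \ref{T1} from a finer statement.

\begin{thm}\label{T:Transitive}
If $g\geq2$ and $w$ is irrational, then $\cT(w)$ has a nonhyperelliptic leaf, and $\cK$ permutes its nonhyperelliptic leaves transitively.
\end{thm}

Fix $\varepsilon\in(0,\frac12)$ satisfying \eqref{E:Eps}. Call $x\in\cS$ \emph{small} if $0<w(x)<\varepsilon$. A \emph{frame} is a set of $g$ small classes whose images form a basis of a Lagrangian summand of $H$. Call $h\in H$ \emph{irrational} if $w$ is irrational on some lift of $h$ to $V$. The image of a small class is irrational. Lemma \ref{L:Algebra} (2) and the density of irrational rotations give the following.
\begin{itemize}
\item[$(\dagger)$] If $h$ is irrational and $y+kh\in H$ is primitive for all $k\in\bZ$, then infinitely many of the $y+kh$ have small lifts.
\end{itemize}

A \emph{banana} is a multicurve $\cB=\{a_0,\dots,a_g\}$ that cuts the surface into two spheres, one of which, the upper one, has no marked points. Orient $a_i$ so that $w(a_i)$ is its angle on the upper sphere. Then $\sum w(a_i)=g-1$. So if $\{\hat a_1,\dots,\hat a_g\}$ is a frame, then $\cB$ is a cusp of a unique leaf $L_\cB\subseteq\cT(w)$. By Lemma \ref{L:Algebra} (3), every frame comes from a banana.

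\begin{lem}\label{L:Frame}
The $\cK$-orbit of $L_\cB$ depends only on the frame.
\end{lem}
\begin{proof}
Let $\Pi\subseteq H$ be the Lagrangian. Two bananas with the given frame differ by a mapping class that fixes each element of the frame. Let $G$ be the group of automorphisms of $V$ induced by such mapping classes. It suffices to find generators of $G$ that are realized, for every banana $\cB$ with this frame, by mapping classes $h$ with $L_{h\cB}=L_\cB$.

The image of $G$ in $\Sp(H)$ is generated by twists about the $a_i$ and about curves in the upper sphere enclosing two of them. By Lemma \ref{L:Algebra} (1), the kernel is $\Hom(H/\Pi,V_0)=\Pi\otimes V_0$. Pushing $p_k$ around $a_i$ in the lower sphere realizes $a_i\otimes\epsilon_k$. All of these fix $\cB$. If $g=2$ we are done, since $\epsilon_0=\sum\epsilon_k$.

For $g\geq3$ it remains, by symmetry, to realize $a_1\otimes\epsilon_0$. Split $\{a_1,a_2\}$ off the upper sphere along a curve $d$. Split $\{a_0,a_2\}$ off the lower sphere, and contract $a_0$. From the resulting vertex, split off $\{d,a_2\}$ along a curve $\gamma$. This is a cusp of $L_\cB$, and $h=T_\gamma T_{a_1}^{-1}$ has type $0$. The map $h$ fixes this cusp. It also preserves the weights of all curves used, as their classes lie in $\Pi$. So $L_{h\cB}=L_\cB$.
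\end{proof}

Call two frames \emph{equivalent} if they give the same $\cK$-orbit of leaves.

\begin{lem}\label{L:Share}
Two frames with a common element are equivalent.
\end{lem}
\begin{proof}
Suppose first that the frames are $\{x_1,\dots,x_g\}$ and $\{x_1,\dots,x_{g-1},y\}$ with $\langle x_g,y\rangle=\pm1$. Given a banana $\cB$ for the first, isolate $a_0,a_g$ along a curve $c$ and contract them to form a torus $T$. By Lemma \ref{L:Algebra} (3), we can choose $\cB$ and $c$ so that $y=\hat b$ for a curve $b\subset T$. Choose $b'\subset T$ so that $b,b',c$ bound a pair of pants on the lower side of $b$. Then $\cB'=\{b',a_1,\dots,a_{g-1},b\}$ is a banana for the second frame.

Both $L_\cB$ and $L_{\cB'}$ degenerate to $T$ and a sphere. By Proposition \ref{P:GenusOne} (1), the two leaves on $T$ differ by a product $h$ of twists about curves separating $T$. So $L_{\cB'}=L_{h\cB}$, and $h\cB$ has the same frame as $\cB$. Now apply Lemma \ref{L:Frame}.

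In general, let $x_1$ be the common element. By $(\dagger)$, every primitive class in $x_1^\perp/x_1$ has a small lift. Hatcher-Thurston \cite{HT} show that any two cut systems are joined by moves that replace one curve by a curve meeting it once and missing the others. Apply this in genus $g-1$ and lift to frames. A change of lift or of sign is achieved by replacing a class by a dual class and then replacing it back.
\end{proof}

\begin{lem}\label{L:AllFrames}
Frames exist, and any two are equivalent.
\end{lem}
\begin{proof}
Some member of a basis of $H$ is irrational, so small classes exist by $(\dagger)$. Call two classes \emph{adjacent} if their images in $H$ are orthogonal and form part of a basis. By $(\dagger)$, a small class, or an adjacent pair of small classes, extends to a frame. By Lemma \ref{L:Share}, it remains to join any two small classes by a chain of adjacent small classes. We use the same letter for a class and its image.

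Suppose that $x,z$ form part of a basis of $H$, that $d=\langle x,z\rangle\neq0$, and that $\{x,z\}^\perp$ contains an irrational class. In a suitable symplectic basis, $x=a_1$ and $z=db_1+a_2$. The lattice $\{x,z\}^\perp$ has basis $a_2,\,a_1+db_2,\,a_3,b_3,\dots,a_g,b_g$. Let $h$ be an irrational member of this basis. For every $k$, the class $a_2+(a_1+db_2)+kdh$ is adjacent to both $x$ and $z$. By $(\dagger)$, $x$ and $z$ have a common small neighbor.

For a fixed small $x$, the last two conditions on $z$ hold outside finitely many proper subspaces. This is clear for $d\neq0$. If $\kappa$ is irrational, every class is irrational. If $\kappa$ is rational, the classes in $x^\perp$ that are not irrational form a proper saturated subgroup $N$. Then $\{x,z\}^\perp\subseteq N$ forces equality, so that $z\perp N\neq0$.

Now let $x,x'$ be small, and choose a surjection $\phi:H\to\bZ$ that kills both. Any $z$ with $\phi(z)=1$ forms part of a basis with $x$, and also with $x'$. Choose such a $z_0$ outside the exceptional subspaces for $x$ and $x'$. By $(\dagger)$, some $z_0+kx$ also lies outside them and has a small lift. This joins $x$ to $x'$ in four steps.
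\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Transitive}]
Suppose that some $L_\cB$ were hyperelliptic. After forgetting points of order zero, the involution would permute the short curves $a_i$. Since it is $-1$ on $H$, it would reverse $a_1$, which forces $w(a_1)=0$. So $L_\cB$ is nonhyperelliptic.

By Proposition \ref{P:Glue} (2), there is a nonempty open subset of $\cT_{g,n}$ all of whose leaves have a banana cusp in which $a_1,\dots,a_g$ have winding numbers in $(0,\varepsilon)$. By Theorem \ref{T:Dense}, every nonhyperelliptic leaf of $\cT(w)$ meets a translate of this set. So it equals $L_\cB$ for some frame. Lemma \ref{L:AllFrames} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The components of $\Hol^{-1}(\chi)$ are the leaves of the framings that lift $\chi$. As $\cK\subseteq\Mod[\chi]$, Theorem \ref{T:Transitive} identifies the nonhyperelliptic components of $\cF_g(\kappa,\chi)$ with the $\Mod[\chi]$-orbits of such framings.

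By Lemma \ref{L:Algebra} (1), $\cI$ acts on framings by exactly the translations in $H^1(\Sigma_g;\Lambda)$, where $\Lambda=2\bZ+\sum\bZ m_i$. The integral translations preserve $\chi$. They include $2H^1(\Sigma_g;\bZ)$, which gives the bijection. If $1\in\Lambda$, they act transitively on the lifts of $\chi$.

Otherwise $\Lambda\cap\bZ=2\bZ$. For almost every $\chi$, the induced map $H\to\bR/(\bZ+\Lambda)$ is injective. Then $\Mod[\chi]\subseteq\cI$, and it fixes every spin lift.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S:Teich}

Call a framing \emph{generic} if it induces an injection $H_1(\Sigma_g)\to\bR/(\bQ+\sum\bQ m_i)$. Its restriction to any piece of any multicurve is again generic. A generic framing has nonempty fiber unless $g=1$ and $\kappa=0$, by Section \ref{S:GenusOne} and Theorem \ref{T:Transitive}. For $g\geq2$ it is not invariant under any hyperelliptic involution, so it has no hyperelliptic leaves.

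We repeatedly use an observation of Putman \cite{Put}. To show that a function on a group orbit $Gx$ is constant, it is enough to compare $hx$ with $hsx$ for all $h\in G$ and all $s$ in a generating set. We use the standard twist generators of $\Mod$; see \cite[Section 4.4]{FM} and \cite{Ger}.

\begin{prop}\label{P:Generic}
Let $w$ be generic, with no order zero. Suppose that $g\geq3$, or that $(g,n)=(2,2)$ with $m_1\in(-1,-\frac12)$ irrational. Then $\cT(w)$ is connected.
\end{prop}
\begin{proof}
Induct on $2g+n$. We will construct a leaf that does not depend on any choices. It is then $\cK$-invariant, so it is the only leaf by Theorem \ref{T:Transitive}.

For an arc $\alpha$ between two special points, let $\partial\alpha$ be the boundary of a neighborhood of $\alpha$. In positive genus, the mapping class group is generated by the stabilizer of $\alpha$ and the twist about one nonseparating curve $c$ that crosses $\alpha$ once. Suppose that each arc $\alpha$ between the two points determines a leaf $L(\alpha)$ by degeneration along $\partial\alpha$. Suppose also that $\alpha\cup c$ always lies in a torus with exactly three special points, all of nonzero order, that is a piece of a degeneration. By Lemma \ref{L:ThreePoints} that torus has one leaf, which degenerates along both $\partial\alpha$ and $\partial(T_c\alpha)$. So $L(\alpha)=L(T_c\alpha)$, and $L(\alpha)$ is independent of $\alpha$. We call this the \emph{arc argument}.

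\noindent\textbf{Case 1: $g\geq3$ and $n\geq2$.} We may assume that $m_1+m_2\neq0$. By induction, an arc $\alpha$ from $p_1$ to $p_2$ determines a unique leaf that degenerates along $\partial\alpha$. A neighborhood of $\alpha\cup c$ is a torus with orders $m_1$, $m_2$, $-m_1-m_2$. So the arc argument applies.

\noindent\textbf{Case 2: $n=1$, or $(g,n)=(2,2)$.} Let $p$ be the point of positive order. Here call an oriented nonseparating curve $a$ \emph{small} if $0<w(a)<\frac12$, and write $a^+$ and $a^-$ for its upper and lower ends. For an arc $\alpha$ from $a^-$ to $p$, the multicurve $\{a,\partial\alpha\}$ is admissible. Its upper piece has a connected fiber, by induction or by Lemma \ref{L:ThreePoints}. So it determines a leaf.

Apply the arc argument to the surface cut along $a$. If $n=1$, use the multicurve formed by $a$ and the boundary of a neighborhood of $\alpha\cup c$. Both edges point into that neighborhood, with weights $w(a)$ and $2g-4-w(a)$. If $g=2$, use $\{a,\partial\beta\}$, where $\beta$ is an arc from $a^+$ to $p_1$ that misses $\alpha\cup c$. Both edges point into the torus, with weights $w(a)$ and $-m_1-w(a)$. So in either case the leaf depends only on $a$. Call it $L(a)$.

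Let $a,b$ be disjoint small curves whose union is nonseparating. Choose a third curve that, with $a$ and $b$, bounds a sphere containing $P$, $a^-$, and $b^-$. Its angle on the other side is $2g-3-w(a)-w(b)>0$, so the three curves are admissible. Take a leaf that degenerates along them. Splitting off $\{a^-,p\}$ shows that it is $L(a)$, and splitting off $\{b^-,p\}$ shows that it is $L(b)$.

Call a one-holed torus without marked points a \emph{handle}. By genericity and the Euclidean algorithm, every handle $E$ contains a small curve. Every handle is disjoint from another one. So all small curves in $E$ give the same leaf $L(E)$, and disjoint handles give the same leaf. If $g\geq3$, each standard generator fixes one of $g$ disjoint handles, so $L(E)$ is independent of $E$.

If $g=2$, the kernel of the map to the mapping class group of $\Sigma_2$ is generated by point pushes that each fix one of two disjoint handles. So $L(E)$ depends only on the isotopy class of $E$ in $\Sigma_2$. As $\bZ m_1+\bZ m_2$ is dense, every nonseparating curve in $\Sigma_2$ has a small representative. So two handles that miss a common nonseparating curve give the same leaf. Let $c_1,\dots,c_5$ be the chain of standard generators, and let $E$ be a neighborhood of $c_1\cup c_2$. Only $T_{c_3}$ moves $E$, and both $E$ and $T_{c_3}E$ miss $c_5$. Again $L(E)$ is independent of $E$.
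\end{proof}

For $g\geq4$ and $n=1$, the next proposition follows from \cite{CEP}, whose argument we adapt.

\begin{prop}\label{P:FG}
If $g\geq3$, then $\cK$ is finitely generated.
\end{prop}
\begin{proof}
By Johnson \cite{J1,J3} and the Birman exact sequence, $\cI$ is generated by a finite set $I$ of elements of types $0,\dots,n$. The quotient $\cI/\cK$ is abelian. So by Bieri-Neumann-Strebel \cite{BNS}, $\cK$ is finitely generated if every nonzero homomorphism $\phi:\cI/\cK\to\bR$ lies in the invariant $\Sigma^1(\cI)$. By \cite[Lemma 1.9]{KMM}, it is enough to find a set $J\subseteq\cI-\ker\phi$ whose commutation graph is connected and such that each element of some generating set commutes with an element of $J$.

On an element of type $i$ with curve $c$, the value of $\phi$ is $\pm\phi_i(c)$, where $\phi_i:H\to\bR$ is linear. Since $\phi_1+\dots+\phi_n=(g-1)\phi_0$, there are indices $i\neq j$, with $i\geq1$, such that $\phi_i$ and $\phi_j$ are nonzero.

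Fix an element of type $i$. It pushes $p_i$ along a simple loop. Choose the standard generating curves so that each meets the loop at most once. If such a curve meets the loop, then both lie in a one-holed torus whose only marked point is $p_i$. The complement has genus at least two, so it supports an element of type $j$. That element commutes with the push and with its conjugate by the twist. Hence all elements of type $i$ lie in one component of the commutation graph on the elements of types $i$ and $j$. Moreover, every element of $I$ commutes with some element of type $i$.

So there is a finite set $J_0$ of elements of types $i$ and $j$, with connected commutation graph, such that each element of $I$ commutes with one of them. The group $\Sp(2g,\bZ)$ is Zariski dense in the irreducible variety $\Sp(2g,\bC)$. So for some $h\in\Mod$, $\phi$ vanishes on no element of $J:=hJ_0h^{-1}$. Use the generating set $hIh^{-1}$.
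\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Forget the points of order zero. Let $O\subseteq\cT_{g,n}$ be the union of the regular leaves that are fixed by all of $\cK$. It is open by Proposition \ref{P:FG}, nonempty by Proposition \ref{P:Generic}, and $\Mod$-invariant because $\cK$ is normal. By Theorem \ref{T:Dense}, it contains every irrational nonhyperelliptic leaf.

So $\cK$ acts trivially on the nonhyperelliptic leaves of $\cT(w)$. By Theorem \ref{T:Transitive}, there is exactly one. It is then preserved by the whole stabilizer of $w$, which is the statement about monodromy.
\end{proof}

\end{document}
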